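\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\conv}{\mathrm{conv}}

\title{An exact Kruskal-Katona theorem for convex sets, with applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kruskal-Katona theorem identifies the monotone Boolean functions whose density grows most slowly from one slice of the hypercube to the next. De and Servedio showed that a centrally symmetric convex set also gains density when one passes from a sphere to a smaller concentric sphere. Their argument does not determine the least possible gain or the sets that attain it.

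We solve this extremal problem in every dimension. If a centrally symmetric convex set covers at least as much of the radius-$r$ sphere as a slab does, then the same is true on every smaller sphere. For $n\ge4$ we also prove a stability theorem with a dimension-free constant: a set that is nearly extremal is nearly a slab.

As a consequence, a band has the convex hull of least volume among all symmetric subsets of the sphere of a given measure. This conjecture appears in Lata\l a's 2002 ICM survey and was known for $n\le3$. As a second consequence, the Gaussian S-inequality of Lata\l a and Oleszkiewicz extends to every rotationally invariant log-concave measure, and to many others. As a third, slabs are the hardest targets for the De-Servedio weak learner.
\end{abstract}

\section{Introduction}

Convex sets in Gaussian space resemble monotone Boolean functions in many ways. The two classes have closely parallel learning algorithms \cite{BT96,KOS08}, and the comparison has guided work on influences \cite{DNS22}, polyhedral approximation \cite{DNS24,Nad26} and property testing \cite{CDN25}. De and Servedio \cite{DS19} brought the Kruskal-Katona theorem into this picture, with spheres in the role of slices. Their density increment theorem leads to three further questions.

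\begin{enumerate}
\item The theorem of Kruskal \cite{Kru63} and Katona \cite{Kat68} is exact: it names an extremal family of every size. Which convex sets are extremal?
\item Keevash \cite{Kee08} proved that families which nearly meet the Kruskal-Katona bound have nearly extremal structure. De and Servedio ask whether such stability results have convex analogues.
\item The same extremal problem has an older history in probability. Lata\l a's survey \cite{Lat02} records the conjecture that, among symmetric subsets of $\Sp^{n-1}$ of a given measure, a band has the convex hull of least volume. It also proposes extending the Gaussian S-inequality to rotationally invariant measures. The convex hull conjecture holds for $n\le3$ by work of Sudakov and Zalgaller \cite{SZ74}. To our knowledge it has been open for every $n\ge4$.
\end{enumerate}

\paragraph{Main contributions of this work.}
We prove that slabs are extremal among centrally symmetric convex sets, for all dimensions, densities and pairs of radii. This answers item~1. A quantitative form of the same inequality answers item~2, and integrating it over the radius proves the convex hull conjecture of item~3.

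\subsection{Background: density increments and the S-inequality}

Throughout, $n\ge2$, convex sets are closed and nonempty, and \emph{symmetric} means invariant under $x\mapsto-x$. A \emph{slab} of half-width $a>0$ is a set $\{x:|u\cdot x|\le a\}$ with $u$ a unit vector. We write $\sigma$ for the uniform probability measure on $\Sp^{n-1}$. The \emph{shell density} of $K\subseteq\R^n$ is
\[
\alpha_K(r):=\sigma\{\theta\in\Sp^{n-1}: r\theta\in K\}.
\]
De and Servedio \cite{DS19} proved that if $K$ is symmetric and convex, $\alpha=\alpha_K(r)$ and $0<\kappa<1/10$, then
\begin{equation}\label{eq:DS}
\alpha_K((1-\kappa)r)\ge\alpha+\Omega\big(\kappa\,\alpha^2(1-\alpha)^2\big).
\end{equation}
Their proof averages over random two-dimensional sections.

The closest exact result is the \emph{S-inequality}, conjectured by Shepp in 1969 and proved by Lata\l a and Oleszkiewicz \cite{LO99} after partial results in \cite{SZ74,KS93}. It says that if a symmetric convex set $K$ and a slab $S$ have the same Gaussian measure, then $tK$ has at least the Gaussian measure of $tS$ for all $t\ge1$. It is the source of the Poincar\'e inequality for convex influences \cite{DNS22}. It compares only Gaussian averages of $\alpha_K$ and $\alpha_S$, whereas a Kruskal-Katona theorem must compare their values on individual spheres.

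\subsection{Our main structural result: slabs are extremal}

\begin{theorem}[Exact Kruskal-Katona for symmetric convex sets]\label{thm:main}
Let $K\subseteq\R^n$ be symmetric and convex, and let $S$ be a slab. If $\alpha_K(r)\ge\alpha_S(r)$, then $\alpha_K(r')\ge\alpha_S(r')$ for every $0<r'<r$.
\end{theorem}

Every density in $(0,1)$ is attained by a slab, so the bound cannot be improved for any choice of the parameters. It has the following dimension-free form, in which $\Phi$ and $\varphi$ denote the standard normal distribution function and density.

\begin{corollary}\label{cor:free}
Let $n\ge3$ and let $K$ be symmetric and convex with $\alpha_K(r)=2\Phi(s)-1$, where $0<s<\infty$. Then $\alpha_K(r')\ge2\Phi(sr/r')-1$ for all $0<r'<r$.
\end{corollary}

Slabs attain this bound as $n\to\infty$. For small $\kappa$ it gives an increment of order $\kappa\,\alpha(1-\alpha)\ln\frac{e}{1-\alpha}$ in place of the one in \eqref{eq:DS}.

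When $0<\alpha_K(r)<1$, let $w_K(r)$ be the half-width of a slab that has the same density as $K$ at radius $r$. Theorem~\ref{thm:main} says that $w_K$ is non-increasing. The next theorem says that $w_K$ can be nearly constant only if $K$ is close to a slab. (Theorem~\ref{thm:formal} is a more general statement, with no restriction to densities above $0.1$.)

\begin{theorem}[Stability, special case]\label{thm:stab}
Let $n\ge4$ and $0<r'<r$, and let $K$ be symmetric and convex with $\alpha_K(r)\ge0.1$ and $\alpha_K(r')<1$. If $w_K(r')\le(r/r')^{\epsilon}\,w_K(r)$, then there are a slab $S\supseteq K$ and a radius $t\in[r',r]$ with $\alpha_S(t)-\alpha_K(t)\le C\epsilon$. Here $C$ is an absolute constant.
\end{theorem}

\subsection{The ideas underlying Theorems \ref{thm:main} and \ref{thm:stab}}

The first step is taken from \cite{LO99}, and the use of isoperimetry to study dilations goes back to Landau and Shepp \cite{LS70}. Suppose that $K$ has inradius $\sin\beta$, and let $A=K\cap\Sp^{n-1}$. Since $K$ contains a ball, dilating $K$ moves the boundary of $A$ at speed at least $\tan\beta$. Since $K$ is symmetric, $A$ lies in a band of angular half-width $\beta$. So it suffices to show that, among symmetric subsets of this band with a given measure, a narrower band minimizes the perimeter up to the factor lost in the speed. The difficulty is that bands are in general not isoperimetric minimizers, even among symmetric sets. We treat narrow and wide bands differently.

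\emph{Narrow bands.} By symmetry we may fold the band along its equator. We then stretch the interval of latitudes $[0,\beta]$, preserving measure, onto a half-line in a rescaled Gaussian space. The scale is chosen so that no stretching occurs at the edge of the band. The Gaussian isoperimetric inequality now gives a lower bound that is exact when $A$ is the whole band. A monotonicity argument reduces all other cases to an inequality in one variable. The tools here are Bobkov's inequality and its tensorization \cite{Bob97,BL96,BM00}. Comparison through measure-preserving maps appears in \cite{BrM02}, and second-order differential inequalities for isoperimetric profiles go back to \cite{BP86}.

\emph{Wide bands.} The Gaussian comparison loses too much when the two caps outside the band are small. Here we regard a symmetric set as a subset of real projective space, where Viana \cite{Via23} has solved the isoperimetric problem. Comparing his candidate minimizers shows that wide bands do minimize the perimeter among symmetric sets.

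The two methods overlap, and we switch between them at $\tan^2\beta=3/(n-1)$. The proof does not use the Gaussian S-inequality.

\subsection{Applications and consequences of our Kruskal-Katona theorem}

\subsubsection{Convex hulls of subsets of the sphere}

\begin{theorem}\label{thm:hull}
Let $A\subseteq\Sp^{n-1}$ be a symmetric Borel set, and let $Z=\{x\in\Sp^{n-1}:|x_1|\le a\}$ satisfy $\sigma(Z)=\sigma(A)>0$. Then $\vol(\conv A)\ge\vol(\conv Z)$.
\end{theorem}

This is the conjecture in item~3.

\subsubsection{The S-inequality for rotationally invariant measures}

\begin{theorem}\label{thm:S}
Let $\mu$ be a probability measure on $\R^n$ with density $f(|x|)$, where $s\mapsto f(e^s)$ is log-concave. Let $K$ be symmetric and convex, and let $S$ be a slab. If $\mu(K)\ge\mu(S)$, then $\mu(tK)\ge\mu(tS)$ for all $t\ge1$.
\end{theorem}

The hypothesis holds for every rotationally invariant log-concave density, including the Gaussian and the uniform density on a ball. It also holds for the multivariate Cauchy and Student densities.

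It would not be enough to assume that $f$ is non-increasing. In the plane, let $\mu$ be the average of the uniform measures on the centered discs of radii $1$ and $L$. Let $K$ be the unit disc, and let $S$ be a slab with $\mu(S)=\mu(K)$. As $L\to\infty$ the half-width of $S$ tends to $1$. So $\mu(2S)=\frac12+\Theta(L^{-1})$, while $\mu(2K)=\frac12+2L^{-2}$.

\subsubsection{Weak learning}

The weak learner of \cite{DS19} for symmetric convex sets outputs the empty set, the whole space, or a centered ball. The next theorem identifies its worst case.

\begin{theorem}\label{thm:ball}
Let $\mu$ be any rotationally invariant probability measure. Let $K$ be symmetric and convex, and let $S$ be a slab with $\mu(S)=\mu(K)$. Then $\mu(K\cap B)\ge\mu(S\cap B)$ for every closed centered ball $B$. Hence each of the three hypotheses above has error on $K$ at most its error on $S$.
\end{theorem}

\subsection{Directions for future work}

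We have not determined the extremal sets among convex subsets of $\mathbb C^n$ that are invariant under multiplication by unit complex numbers. Cylinders are the natural candidates, and Tkocz \cite{Tko11} proved a partial result in Gaussian space. Our treatment of wide bands would need an isoperimetric theorem in complex projective space. It would also be interesting to prove Theorem~\ref{thm:main} without using \cite{Via23}.

\section{Kruskal-Katona for convex sets}\label{sec:main}

Let $K\ne\R^n$ be symmetric and convex with nonempty interior, and let $w$ be the radius of the largest centered ball in $K$. After a rotation, $we_1\in\partial K$. A hyperplane supporting $K$ at this point also supports the ball, so by symmetry
\[
K\subseteq S_K:=\{x:|x_1|\le w\}.
\]
In particular $\alpha_K(r)=1$ for $r\le w$ and $\alpha_K(r)<1$ for $r>w$. Put $c=10^{-5}$ if $n\ge4$, and $c=0$ if $n\in\{2,3\}$.

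\begin{theorem}\label{thm:formal}
If $w<r'<r$ and $\alpha_K(r)>0$, then
\[
\ln\frac{w_K(r')}{w_K(r)}\ \ge\ c\int_{r'}^{r}\big(\alpha_{S_K}(t)^2-\alpha_K(t)^2\big)\frac{dt}{t}\ \ge\ 0 .
\]
\end{theorem}

Theorem~\ref{thm:main} follows. It is trivial if $K=\R^n$, vacuous if $K$ has empty interior, and trivial if $r'\le w$. In the remaining case, if $S$ has half-width $a$, the hypothesis gives $w_K(r)\ge a$. Hence $w_K(r')\ge a$, which is the conclusion. Theorem~\ref{thm:stab} also follows, since under its hypotheses the integrand is at least $0.2\,(\alpha_{S_K}(t)-\alpha_K(t))$.

\subsection{Proof of Theorem \ref{thm:formal}}

Set $k:=n-2$. The \emph{latitude} of $x\in\Sp^{n-1}$ is $\phi=\arcsin x_1$, and $Z_\beta$ denotes the band $\{|\phi|\le\beta\}$. We write $\Per$ for the (De Giorgi) perimeter on $\Sp^{n-1}$, divided by the total area of the sphere. Define
\[
p(\phi):=\frac{\cos^k\phi}{\int_0^{\pi/2}\cos^k t\,dt},\qquad v(\beta):=\int_0^\beta p,\qquad J(\beta):=p(\beta)\tan\beta .
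\]
Then $\sigma(Z_\beta)=v(\beta)$ and $\Per(Z_\beta)=p(\beta)$. We also record that
\begin{equation}\label{eq:J}
J'(\beta)=p(\beta)\big(1-(k-1)\tan^2\beta\big).
\end{equation}
The main ingredient is the following lemma, which does not involve convexity.

\begin{lemma}[Isoperimetry inside a band]\label{lem:band}
Let $0<b\le\beta<\pi/2$, and let $A\subseteq Z_\beta$ be a symmetric Borel set with $\sigma(A)=v(b)$. Then
\[
\tan\beta\cdot\Per(A)\ \ge\ J(b)\,\exp\big(c\,(v(\beta)^2-v(b)^2)\big).
\]
\end{lemma}

We prove the lemma in Section~\ref{sec:band}, and assume it for the rest of this section.

Let $g$ be the restriction to $\Sp^{n-1}$ of the Minkowski functional $\|\cdot\|_K$. This functional is $(1/w)$-Lipschitz, and its radial derivative at a unit vector equals $g$. So the spherical gradient satisfies
\[
|\nabla g|^2\le w^{-2}-g^2\qquad\text{almost everywhere.}
\]
For $s\in[1/r,1/r']$ let $A_s:=\{g\le s\}$, and define $b=b(s)$ and $\beta=\beta(s)$ by
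\[
v(b)=\sigma(A_s)=\alpha_K(1/s),\qquad \sin\beta=ws .
\]
The set $A_s$ is symmetric and lies in $Z_\beta$. Moreover $v(\beta)=\alpha_{S_K}(1/s)$ and $w_K(1/s)=(\sin b)/s$.

Since $\sqrt{w^{-2}-s^2}=s\cot\beta$, the coarea formula gives, for $\delta>0$,
\[
\int_s^{s+\delta}\Per(A_t)\,dt=\int_{\{s<g\le s+\delta\}}|\nabla g|\,d\sigma\le s\cot\beta\cdot\big(\sigma(A_{s+\delta})-\sigma(A_s)\big).
\]
The function $b$ is non-decreasing, so it is differentiable almost everywhere. Letting $\delta\to0$ and applying Lemma~\ref{lem:band}, we get for almost every $s$
\[
s\,p(b)\,b'(s)\ \ge\ \tan\beta\cdot\Per(A_s)\ \ge\ p(b)\tan b\cdot\big(1+c\,(v(\beta)^2-v(b)^2)\big).
\]
Equivalently,
\[
\frac{d}{ds}\ln\sin b(s)\ \ge\ \frac{1+c\,(v(\beta)^2-v(b)^2)}{s}.
\]
The increment of a non-decreasing function is at least the integral of its derivative. Integrating over $[1/r,1/r']$ and substituting $t=1/s$ proves the theorem. \qed

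\section{Background results on isoperimetry}\label{sec:background}

Let $I:=\varphi\circ\Phi^{-1}$ on $(0,1)$, with $I(0)=I(1)=0$. Then $I'=-\Phi^{-1}$ and $II''=-1$.

\begin{theorem}[Bobkov \cite{Bob97}; Bakry and Ledoux \cite{BL96}]\label{thm:bobkov}
Let $\rho=1$ on $\R$ with the standard Gaussian measure, and let $\rho=\sqrt{k-1}$ on $\Sp^k$, $k\ge2$, with the uniform measure. In both cases every locally Lipschitz function $f$ with values in $[0,1]$ satisfies
\[
\rho\, I(\E f)\le\E\sqrt{\rho^2I(f)^2+|\nabla f|^2}.
\]
\end{theorem}

For $0\le i\le k$ consider the tubes $\{x\in\Sp^{n-1}:x_1^2+\dots+x_{i+1}^2\le\sin^2\phi\}$. Such a tube has perimeter $p_i(\phi)$ and measure $\int_0^\phi p_i$, where
\[
p_i(\phi):=\frac{\sin^i\phi\,\cos^{k-i}\phi}{\int_0^{\pi/2}\sin^i t\cos^{k-i}t\,dt}.
\]
Let $P_i(u)$ be the perimeter of the tube of measure $u$. The tubes with $i=0$ are the bands, so $p_0=p$.

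Viana proved that the solutions of the isoperimetric problem in real projective space are tubular neighborhoods of projective subspaces, points included. Lifted to the sphere, his theorem gives the following.

\begin{theorem}[Viana \cite{Via23}]\label{thm:viana}
Every symmetric Borel set $A\subseteq\Sp^{n-1}$ with $0<\sigma(A)<1$ satisfies $\Per(A)\ge\min_{0\le i\le k}P_i(\sigma(A))$.
\end{theorem}

Put $h_i:=-p_i'/p_i=(k-i)\tan\phi-i\cot\phi$. At the point $u=\int_0^\phi p_i$ we have $P_i'=-h_i$, and hence
\begin{equation}\label{eq:ode}
-P_iP_i''=h_i'=(k-i)\sec^2\phi+i\csc^2\phi\ \ge\ k .
\end{equation}
From now on $\rho:=\sqrt{k-1}$ whenever $k\ge2$. For $\lambda>0$ we define the \emph{model profile}
\[
G_\lambda(u):=\rho\lambda\, I(u/\lambda),\qquad 0\le u\le\lambda .
\]
It satisfies $G_\lambda G_\lambda''=-\rho^2$.

\begin{fact}\label{fact:compare}
Let $k\ge2$ and $0<u_0<\min\{\lambda,1\}$. If $P_i(u_0)\ge G_\lambda(u_0)$, then $P_i\ge G_\lambda$ on $(0,u_0]$.
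\end{fact}

\begin{proof}
Consider a maximal subinterval on which $P_i<G_\lambda$. On it, \eqref{eq:ode} gives $P_i''\le-\rho^2/P_i\le G_\lambda''$, so $P_i-G_\lambda$ is concave. The difference tends to $0$ at both endpoints; for an endpoint at $0$ this holds because $0<P_i<G_\lambda\to0$. A concave function that vanishes at both ends of an interval is nonnegative on it, a contradiction.
\end{proof}

Finally, we use the ratio
\[
M(a):=\frac{\Phi(a)}{\varphi(a)}=\int_0^\infty e^{as-s^2/2}\,ds .
\]
It is an increasing convex bijection from $\R$ to $(0,\infty)$, and $M'=1+aM$. A standard normal variable conditioned to be at most $a$ has variance $1-M'(a)/M(a)^2$. Hence $M'\le M^2$, so $1/M$ is $1$-Lipschitz.

\section{Isoperimetry inside a band: proof of Lemma \ref{lem:band}}\label{sec:band}

We may assume that $A$ has finite perimeter.

Suppose first that $k\le1$. The vector field $X=\tan\phi\,\nabla\phi$ has length at most $\tan\beta$ on $Z_\beta$, and its divergence is $1-(k-1)\tan^2\phi$. This is non-decreasing in $|\phi|$, so among sets of measure $v(b)$ its integral is smallest on $Z_b$. By the divergence theorem and \eqref{eq:J},
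\[
\tan\beta\cdot\Per(A)\ge\int_A\operatorname{div}X\,d\sigma\ge\int_{Z_b}\operatorname{div}X\,d\sigma=J(b).
\]

For the rest of the section $k\ge2$, and we define the threshold $\beta_*$ by
\[
\tan^2\beta_*=\frac{3}{k+1}.
\]
Since $p$ is decreasing, $v(\beta)\ge\beta p(\beta)$. So for every $\beta\in(0,\pi/2)$,
\begin{equation}\label{eq:tan}
\frac{d}{d\beta}\ln\tan\beta=\frac1{\sin\beta\cos\beta}\ge\frac1\beta\ge\frac{p(\beta)}{v(\beta)}\ge 2c\,v(\beta)p(\beta).
\end{equation}

\subsection{Narrow bands: comparison with Gaussian space}\label{sec:narrow}

For $\beta\in(0,\pi/2)$ define the smooth functions $a=a(\beta)$ and $\lambda=\lambda(\beta)$ by
\[
M(a)=\frac{\rho\, v(\beta)}{p(\beta)},\qquad \lambda=\frac{v(\beta)}{\Phi(a)} .
\]
These are chosen so that
\begin{equation}\label{eq:match}
G_\lambda(v(\beta))=p(\beta)\qquad\text{and}\qquad G_\lambda'(v(\beta))=-\rho a .
\end{equation}
For $0<u\le v(\beta)$ put $\Psi(\beta,u):=\tan\beta\cdot G_{\lambda(\beta)}(u)$. Thus $\Psi(\beta,v(\beta))=J(\beta)$.

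\begin{claim}\label{clm:model}
Every symmetric Borel set $A\subseteq Z_\beta$ satisfies $\Per(A)\ge G_{\lambda(\beta)}(\sigma(A))$.
\end{claim}

\begin{proof}
Let $f:\Sp^{n-1}\to[0,1]$ be smooth and even, with $f=0$ outside $Z_\beta$. We first show that
\begin{equation}\label{eq:functional}
\int\sqrt{\rho^2I(f)^2+|\nabla f|^2}\,d\sigma\ \ge\ G_\lambda\Big(\int f\,d\sigma\Big).
\end{equation}
Write points of the sphere as $(\sin\phi,\cos\phi\cdot\xi)$ with $\xi\in\Sp^k$, and let $m(\phi):=\E_\xi f$. The function $m$ is even because $f$ is. Also
\[
|\nabla f|^2=(\partial_\phi f)^2+\frac{|\nabla_\xi f|^2}{\cos^2\phi}\ge(\partial_\phi f)^2+|\nabla_\xi f|^2 .
\]
For each fixed $\phi$, the triangle inequality in $\R^2$ and Theorem~\ref{thm:bobkov} on $\Sp^k$ give
\[
\E_\xi\sqrt{\rho^2I(f)^2+|\nabla f|^2}\ \ge\ \sqrt{\rho^2I(m)^2+m'(\phi)^2}.
\]
Now use $u=v(\phi)$ as the variable, and write $\dot m=dm/du$. Then $m'(\phi)=P_0(u)\dot m$. By \eqref{eq:match} and Fact~\ref{fact:compare}, $P_0\ge G_\lambda$ on $(0,v(\beta)]$. So the left side of \eqref{eq:functional} is at least
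\[
\int_0^{v(\beta)}\sqrt{\rho^2I(m)^2+G_\lambda(u)^2\,\dot m^2}\;du .
\]
Substitute $u=\lambda\Phi(z)$ for $z\le a$, so that $G_\lambda(u)\dot m=\rho\,dm/dz$. The function $m$ vanishes at $z=a$, and extending it by $0$ for $z>a$ gives a locally Lipschitz function on $\R$. By Theorem~\ref{thm:bobkov} on $\R$, the last integral equals
\[
\rho\lambda\int_\R\sqrt{I(m)^2+(dm/dz)^2}\,\varphi(z)\,dz\ \ge\ \rho\lambda\, I\Big(\int_\R m\,\varphi\,dz\Big).
\]
Since $\int m\varphi\,dz=\lambda^{-1}\int f\,d\sigma$, this proves \eqref{eq:functional}.

Now fix $\beta'\in(\beta,\pi/2)$. Average rotations of $\mathbf 1_A$ against smooth probability densities on $SO(n)$ whose supports shrink to the identity. This gives smooth even functions $f_j\to\mathbf 1_A$ in $L^1$ that eventually vanish outside $Z_{\beta'}$. They satisfy $\int|\nabla f_j|\,d\sigma\le\Per(A)$ and $\int I(f_j)\,d\sigma\to0$. Applying \eqref{eq:functional} with $\beta'$ in place of $\beta$ gives $\Per(A)\ge G_{\lambda(\beta')}(\sigma(A))$. Let $\beta'\downarrow\beta$.
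\end{proof}

It remains to compare $\Psi$ with $J$. This comes down to the following estimate, which is proved in Appendix~\ref{app:calc}.

\begin{claim}\label{clm:calc}
For $\tau\ge0$ let
\[
\ell(\tau):=\int_0^\infty e^{(\tau-1)t-\tau t^2/2}\,dt,\qquad
R_k(\tau):=\int_0^1\Big(1+\frac{\tau(1-z^2)}{k-1}\Big)^{(k-1)/2}dz .
\]
If $k\ge2$ and $0\le\tau\le3(k-1)/(k+1)$, then $R_k(\tau)\ge\ell(\tau)+\tau/200$.
\end{claim}

\begin{claim}\label{clm:mono}
If $0<b\le\beta\le\beta_*$, then $\Psi(\beta,v(b))\ge J(b)\exp\big(c\,(v(\beta)^2-v(b)^2)\big)$.
\end{claim}

\begin{proof}
We have $\Psi(b,v(b))=J(b)$ and $v'=p$. So it suffices to prove that
\begin{equation}\label{eq:goal}
\partial_\beta\ln\Psi(\beta,u)\ge2c\,v(\beta)p(\beta)\qquad\text{for }0<\beta\le\beta_*\text{ and }0<u\le v(\beta).
\end{equation}
Let $z=\Phi^{-1}(u/\lambda)$, so that $z\le a$. Differentiating in $\lambda$ gives $\partial_\lambda\ln G_\lambda(u)=(1+zM(z))/\lambda=M'(z)/\lambda$. Therefore
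\[
\partial_\beta\ln\Psi(\beta,u)=\frac1{\sin\beta\cos\beta}+\frac{\lambda'(\beta)}{\lambda(\beta)}\,M'(z).
\]
Since $0<M'(z)\le M'(a)$, this quantity lies between $1/(\sin\beta\cos\beta)$ and its value at $u=v(\beta)$. By \eqref{eq:tan}, it is enough to prove \eqref{eq:goal} at $u=v(\beta)$.

Let $W=\tan\beta$, $\tau=\rho^2W^2$ and $a_0=\sqrt\tau-1/\sqrt\tau$. Differentiate the identity $\Psi(\beta,v(\beta))=J(\beta)$, and use \eqref{eq:J} and \eqref{eq:match}. This gives $\partial_\beta\Psi=p(\beta)(1-\rho^2W^2+\rho Wa)$ at $u=v(\beta)$. Dividing by $\Psi=p(\beta)W$,
\[
\partial_\beta\ln\Psi(\beta,u)\big|_{u=v(\beta)}=\rho\,(a-a_0).
\]
The substitution $s=\sqrt\tau\,t$ in the integral for $M$ shows that $M(a_0)=\sqrt\tau\,\ell(\tau)$. The substitution $\sin\phi=z\sin\beta$ shows that
\[
\frac{v(\beta)}{p(\beta)}=\int_0^\beta\frac{\cos^k\phi}{\cos^k\beta}\,d\phi=W\int_0^1\big(1+W^2(1-z^2)\big)^{(k-1)/2}dz ,
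\]
so $M(a)=\sqrt\tau\,R_k(\tau)$. Because $\beta\le\beta_*$, we have $\tau\le3(k-1)/(k+1)$. Claim~\ref{clm:calc} therefore gives $a\ge a_0$ and $\ell\le R_k\le e^{\tau/2}\le e^{3/2}$. As $1/M$ is $1$-Lipschitz,
\[
a-a_0\ \ge\ \frac1{M(a_0)}-\frac1{M(a)}=\frac{R_k-\ell}{\sqrt\tau\,\ell R_k}\ \ge\ \frac{\sqrt\tau}{200e^3}.
\]
Finally, the Wallis identity $\int_0^{\pi/2}\cos^k\cdot\int_0^{\pi/2}\cos^{k+1}=\pi/(2k+2)$ gives $p(0)^2\le2(k+1)/\pi\le2\rho^2$. Hence $v(\beta)p(\beta)\le\beta\,p(0)^2\le2\rho\sqrt\tau$. Since $4c\le1/(200e^3)$, this proves \eqref{eq:goal}.
\end{proof}

\subsection{Wide bands: comparison of tubes}\label{sec:wide}

\begin{claim}\label{clm:tubes}
If $\beta_*\le b<\pi/2$, then $P_i(v(b))\ge p(b)$ for all $0\le i\le k$.
\end{claim}

\begin{proof}
We have $\sin^2\beta_*=3/(k+4)$ and $\int x_1^2\,d\sigma=1/(k+2)$. By Markov's inequality, $1-v(b)\le\frac{k+4}{3(k+2)}\le\frac12$. The case $i=0$ is trivial. For $i=k$ we have $P_k(v(b))=P_0(1-v(b))\ge P_0(v(b))$, since $P_0$ is decreasing. So assume that $1\le i\le k-1$.

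For $0\le i\le k-1$ and $h\ge0$, let $Q_i(h)$ and $\Theta_i(h)$ be the values of $p_i$ and $h_i'$ at the angle where $h_i=h$. Then $Q_i$ decreases from $\max p_i$ to $0$, and
\begin{equation}\label{eq:Q}
(\ln Q_i)'(h)=-h/\Theta_i(h).
\end{equation}
The first three steps below show that
\begin{equation}\label{eq:Qgoal}
Q_i(h)\ge Q_0(h)\qquad\text{for all }h\ge k\tan\beta_* .
\end{equation}

\medskip\noindent\emph{Step 1: the values at $h=0$.}
The maximum of $p_i$ is attained at $\sin^2\phi=i/k$. Let $\Lambda(x):=\Gamma(\frac{x+1}2)\,(2e/x)^{x/2}$. Evaluating the beta integrals gives
\[
\frac{Q_i(0)}{Q_0(0)}=\frac{\sqrt\pi\,\Lambda(k)}{\Lambda(i)\Lambda(k-i)} .
\]
The standard digamma inequality $(\ln\Gamma)'(y+\frac12)>\ln y$ shows that $\Lambda$ is increasing. By Stirling's formula its limit is $\sqrt{2\pi}$. Hence $Q_i(0)/Q_0(0)\ge\sqrt\pi/\Lambda(i)\ge1/\sqrt2$.

\medskip\noindent\emph{Step 2: reduction to $i=1$.}
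Let $y=\tan\phi$ solve $(k-i)y-i/y=h$. By \eqref{eq:ode},
\[
\Theta_i(h)=k+(k-i)y^2+i/y^2=2k+(y-1/y)\,h .
\]
For fixed $h\ge0$ the solution $y$ increases with $i$, so $\Theta_i\ge\Theta_1$. By \eqref{eq:Q}, $Q_i(h)/Q_i(0)\ge Q_1(h)/Q_1(0)$.

\medskip\noindent\emph{Step 3: the case $i=1$.}
Let $h=(k-1)y-1/y$ and $z=(k-1)y^2$. Then $z\ge1$, and
\[
z+\frac1z=2+\frac{h^2}{k-1},\qquad k^2+h^2=(1+y^2)\big((k-1)^2+y^{-2}\big).
\]
Up to constant factors, $Q_1(h)=y\,(1+y^2)^{-k/2}$ and $Q_0(h)=(k^2+h^2)^{-k/2}$. It follows that
\[
\left(\frac{Q_1(h)/Q_1(0)}{Q_0(h)/Q_0(0)}\right)^2=z\Big(1-\frac{1-1/z}{k}\Big)^k=:E_k(z).
\]
The function $E_k(z)$ is non-decreasing in $z\ge1$ and in $k$. For $h\ge k\tan\beta_*$ we have $z+1/z\ge2+3k^2/(k^2-1)$. We check that $E_k(z)\ge2$ in this range.
\begin{itemize}
\item If $k=2$, then $E_2(z)=(z+2+1/z)/4\ge2$.
\item If $k=3$, then $z\ge5.15$, and $E_3(5.15)>2.01$.
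\item If $k=4$, then $z\ge5$, and $E_4(5)=2.048$.
\item If $k\ge5$, then $z\ge4.75$, and $E_5(4.75)=4.75\cdot(16/19)^5>2.01$.
\end{itemize}
Together with Steps 1 and 2, this proves \eqref{eq:Qgoal}.

\medskip\noindent\emph{Step 4: from perimeter to measure.}
Let $q=p(b)=Q_0(k\tan b)$. By \eqref{eq:Qgoal}, we have $q\le\max p_i$ and $Q_i^{-1}\ge Q_0^{-1}$ on $(0,q]$. Let $[\phi_-,\phi_+]$ be the interval on which $p_i\ge q$. Since $dp_i=-h_i\,p_i\,d\phi$,
\[
\int_{\phi_+}^{\pi/2}p_i\,d\phi=\int_0^q\frac{dt}{Q_i^{-1}(t)}\le\int_0^q\frac{dt}{Q_0^{-1}(t)}=1-v(b).
\]
The reflection $\phi\mapsto\pi/2-\phi$ exchanges $i$ and $k-i$, so also $\int_0^{\phi_-}p_i\,d\phi\le1-v(b)$. Therefore $P_i\ge q$ on the interval $[1-v(b),v(b)]$. This interval contains $v(b)$, because $v(b)\ge\frac12$.
\end{proof}

\subsection{Completing the proof}

If $\beta\le\beta_*$, the lemma follows from Claims~\ref{clm:model} and~\ref{clm:mono}. So suppose that $\beta>\beta_*$, and let $b':=\max\{b,\beta_*\}\le\beta$. We show that for every $i$,
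\begin{equation}\label{eq:last}
\tan b'\cdot P_i(v(b))\ \ge\ J(b)\exp\big(c\,(v(b')^2-v(b)^2)\big).
\end{equation}

If $b\ge\beta_*$, this is Claim~\ref{clm:tubes}. If $b<\beta_*$, then Claim~\ref{clm:tubes} and \eqref{eq:match} give
\[
P_i(v(\beta_*))\ge p(\beta_*)=G_{\lambda(\beta_*)}(v(\beta_*)).
\]
Fact~\ref{fact:compare} then gives $\tan\beta_*\cdot P_i(v(b))\ge\Psi(\beta_*,v(b))$, and Claim~\ref{clm:mono} yields \eqref{eq:last}.

By Theorem~\ref{thm:viana}, we may replace $P_i(v(b))$ by $\Per(A)$ in \eqref{eq:last}. Integrating \eqref{eq:tan} gives
\[
\tan\beta\ge\tan b'\cdot\exp\big(c\,(v(\beta)^2-v(b')^2)\big).
\]
Combining these two inequalities proves Lemma~\ref{lem:band}. \qed

\section{Applications of our Kruskal-Katona theorem}

\subsection{The dimension-free bound: proof of Corollary \ref{cor:free}}

Let $F(a):=\sigma\{|x_1|\le a\}$, and choose $a_0\in(0,1)$ with $F(a_0)=\alpha_K(r)$. Theorem~\ref{thm:main} gives $\alpha_K(r')\ge F(a_0r/r')$. Let $H(a):=2\Phi(sa/a_0)-1$. It suffices to show that $F\ge H$ on $[a_0,1]$, since $F=1$ beyond this interval.

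On $(0,1)$ the density $F'(a)$ is proportional to $(1-a^2)^{(n-3)/2}$. So $\ln(F'/H')$ is a concave function of $a^2$, and $\{F'\ge H'\}$ is an interval. The difference $F-H$ vanishes at $0$ and at $a_0$, and it is positive at $1$. Suppose that it were negative at some $a_1\in(a_0,1)$. Then $F'-H'$ would vanish somewhere in $(0,a_0)$, be negative somewhere in $(a_0,a_1)$, and be positive somewhere in $(a_1,1)$. This is impossible. \qed

\subsection{Convex hulls: proof of Theorem \ref{thm:hull}}

We may assume that $a\le1$. Let $K$ be the closure of $\conv A$, which has the same volume as $\conv A$. Let $S=\{|x_1|\le a\}$, and let $B$ be the closed unit ball, so that $\conv Z=S\cap B$. We have $\alpha_K(1)\ge\sigma(A)=\alpha_S(1)$. By Theorem~\ref{thm:main},
\[
\vol(K)=n\,\vol(B)\int_0^1r^{n-1}\alpha_K(r)\,dr\ \ge\ n\,\vol(B)\int_0^1r^{n-1}\alpha_S(r)\,dr=\vol(S\cap B). \qed
\]

\subsection{Rotationally invariant measures: proofs of Theorems \ref{thm:S} and \ref{thm:ball}}

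Let $D:=\alpha_K-\alpha_S$, and let $r_0\in[0,\infty]$ be the supremum of the radii at which $D\ge0$. By Theorem~\ref{thm:main},
\begin{equation}\label{eq:cross}
D\ge0\ \text{ on }[0,r_0),\qquad D<0\ \text{ on }(r_0,\infty).
\end{equation}
If $X\sim\mu$ is rotationally invariant, then $\mu(K)-\mu(S)=\E\,D(|X|)$.

\begin{proof}[Proof of Theorem \ref{thm:S}]
The density $q$ of $\ln|X|$ is proportional to $e^{ns}f(e^s)$, so it is log-concave. Put $u=\ln t\ge0$ and $s_0=\ln r_0$. Then
\[
\mu(tK)-\mu(tS)=\int_\R D(e^s)\,q(s+u)\,ds .
\]
If $s_0$ is at or above the upper end of the support of $q$, the integrand is nonnegative almost everywhere and we are done. If $s_0$ is at or below the lower end, then \eqref{eq:cross} gives $\mu(K)<\mu(S)$, contrary to the hypothesis.

In the remaining case $q(s_0)>0$. By log-concavity, $q(s+u)q(s_0)-q(s)q(s_0+u)$ is nonnegative for $s<s_0$ and nonpositive for $s>s_0$. Multiply by $D(e^s)$, integrate, and use \eqref{eq:cross}. This gives
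\[
q(s_0)\big(\mu(tK)-\mu(tS)\big)\ \ge\ q(s_0+u)\big(\mu(K)-\mu(S)\big)\ \ge\ 0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Let $B$ have radius $r$. Then
\[
\mu(K\cap B)-\mu(S\cap B)=\E\big[D(|X|)\mathbf 1_{|X|\le r}\big]=-\E\big[D(|X|)\mathbf 1_{|X|>r}\big].
\]
By \eqref{eq:cross}, the middle expression is nonnegative if $r<r_0$, and the last one is nonnegative if $r\ge r_0$. The error of the hypothesis $B$ on the target $K$ is $\mu(K)+\mu(B)-2\mu(K\cap B)$, which is therefore at most its error on $S$. The errors of the two constant hypotheses depend only on $\mu(K)=\mu(S)$.
\end{proof}

\begin{thebibliography}{CDN+25}\small
\bibitem[BL96]{BL96} D.~Bakry and M.~Ledoux. L\'evy-Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \emph{Invent. Math.} 123, 1996.
\bibitem[BM00]{BM00} F.~Barthe and B.~Maurey. Some remarks on isoperimetry of Gaussian type. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36, 2000.
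\bibitem[Bob97]{Bob97} S.~Bobkov. An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. \emph{Ann. Probab.} 25, 1997.
\bibitem[BP86]{BP86} C.~Bavard and P.~Pansu. Sur le volume minimal de $\R^2$. \emph{Ann. Sci. \'Ecole Norm. Sup.} 19, 1986.
\bibitem[BrM02]{BrM02} H.~Bray and F.~Morgan. An isoperimetric comparison theorem for Schwarzschild space and other manifolds. \emph{Proc. Amer. Math. Soc.} 130, 2002.
\bibitem[BT96]{BT96} N.~Bshouty and C.~Tamon. On the Fourier spectrum of monotone functions. \emph{J. ACM} 43, 1996.
\bibitem[CDN+25]{CDN25} X.~Chen, A.~De, S.~Nadimpalli, R.~Servedio and E.~Waingarten. Lower bounds for convexity testing. \emph{SODA}, 2025.
\bibitem[DNS22]{DNS22} A.~De, S.~Nadimpalli and R.~Servedio. Convex influences. \emph{ITCS}, 2022.
\bibitem[DNS24]{DNS24} A.~De, S.~Nadimpalli and R.~Servedio. Gaussian approximation of convex sets by intersections of halfspaces. \emph{FOCS}, 2024.
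\bibitem[DS19]{DS19} A.~De and R.~Servedio. Kruskal-Katona for convex sets, with applications. arXiv preprint, 2019.
\bibitem[Kat68]{Kat68} G.~Katona. A theorem of finite sets. In \emph{Theory of Graphs}, 1968.
\bibitem[Kee08]{Kee08} P.~Keevash. Shadows and intersections: stability and new proofs. \emph{Adv. Math.} 218, 2008.
\bibitem[KOS08]{KOS08} A.~Klivans, R.~O'Donnell and R.~Servedio. Learning geometric concepts via Gaussian surface area. \emph{FOCS}, 2008.
\bibitem[Kru63]{Kru63} J.~Kruskal. The number of simplices in a complex. In \emph{Mathematical Optimization Techniques}, 1963.
\bibitem[KS93]{KS93} S.~Kwapie\'n and J.~Sawa. On some conjecture concerning Gaussian measures of dilatations of convex symmetric sets. \emph{Studia Math.} 105, 1993.
\bibitem[Lat02]{Lat02} R.~Lata\l a. On some inequalities for Gaussian measures. \emph{Proc. ICM Beijing}, vol.~II, 2002.
\bibitem[LO99]{LO99} R.~Lata\l a and K.~Oleszkiewicz. Gaussian measures of dilatations of convex symmetric sets. \emph{Ann. Probab.} 27, 1999.
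\bibitem[LS70]{LS70} H.~Landau and L.~Shepp. On the supremum of a Gaussian process. \emph{Sankhy\=a Ser. A} 32, 1970.
\bibitem[Nad26]{Nad26} S.~Nadimpalli. Optimal sparsification of Gaussian processes. arXiv:2606.19763, 2026.
\bibitem[SZ74]{SZ74} V.~Sudakov and V.~Zalgaller. Some problems on centrally symmetric convex bodies. \emph{Zap. Nauchn. Sem. LOMI} 45, 1974.
\bibitem[Tko11]{Tko11} T.~Tkocz. Gaussian measures of dilations of convex rotationally symmetric sets in $\mathbb C^n$. \emph{Electron. Commun. Probab.} 16, 2011.
\bibitem[Via23]{Via23} C.~Viana. Isoperimetry and volume preserving stability in real projective spaces. \emph{J. Differential Geom.} 125, 2023.
\end{thebibliography}

\appendix
\section{Proof of Claim \ref{clm:calc}}\label{app:calc}

The function $\ell$ is convex, since its integrand is exponential in $\tau$, and $\ell(0)=1$. For $\tau>0$ we have $\ell(\tau)=M(\sqrt\tau-1/\sqrt\tau)/\sqrt\tau$. With $x=(\tau-1)^2/\tau$, the power series of $M$ gives
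\[
\ell(\tau)=\sqrt{\frac{\pi}{2\tau}}\,e^{x/2}+\Big(1-\frac1\tau\Big)\Big(1+\frac x3+\frac{x^2}{3\cdot5}+\frac{x^3}{3\cdot5\cdot7}+\cdots\Big).
\]
From this, $\ell(1)<1.254$, $\ell(\frac32)<1.465$, $\ell(2)<1.731$ and $\ell(3)<2.470$. So the convex function $\tilde\ell(\tau):=\ell(\tau)+\tau/200$ satisfies
\[
\tilde\ell(0)=1,\qquad\tilde\ell(1)<1.26,\qquad\tilde\ell(\tfrac32)<1.48,\qquad\tilde\ell(2)<1.742,\qquad\tilde\ell(3)<2.49 .
\]
In each case below we bound $R_k$ from below by a concave function on an interval. It is then enough to compare that function with $\tilde\ell$ at the two endpoints. We use that $R_k(\tau)$ is non-decreasing in $k$, and that $\int_0^1(1-z^2)^j\,dz$ equals $\frac23,\frac8{15},\frac{16}{35}$ for $j=1,2,3$.

\begin{enumerate}
\item \emph{$k=2$, so that $\tau\le1$.} Here $R_2$ is concave, $R_2(0)=1$, and $R_2(1)=\frac12+\frac\pi4>1.28$.

\item \emph{$k\ge3$ and $0\le\tau\le\frac32$.} Here $R_k\ge R_3=1+\tau/3$, with endpoint values $1$ and $1.5$.

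\item \emph{$\frac32<\tau\le2$, which forces $k\ge4$.} For $y\ge0$ we have $(1+y)^{3/2}\ge1+\frac32y+\frac38y^2-\frac1{16}y^3$. Therefore
\[
R_k\ge R_4\ge1+\frac\tau3+\frac{\tau^2}{45}-\frac{\tau^3}{945}\ge1+\frac\tau3+\frac{\tau^2}{50}\ge1+\frac\tau3+\frac{4\tau-4}{50}.
\]
The last expression equals $1.54$ at $\tau=\frac32$ and exceeds $1.746$ at $\tau=2$.

\item \emph{$2<\tau\le3$, which forces $k\ge6$.} For $y\ge0$ and $m\ge2$ we have $(1+y)^m\ge1+my+\frac{m(m-1)}2y^2$. The hypothesis on $\tau$ can be written as $2\tau/(k-1)\le3-\tau$. Therefore
\[
R_k\ge1+\frac\tau3+\frac\tau{15}\Big(\tau-\frac{2\tau}{k-1}\Big)\ge1+\frac{2\tau(1+\tau)}{15}=\frac16+\frac{4\tau}5+\frac2{15}\Big(\tau-\frac52\Big)^2\ge\frac16+\frac{4\tau}5 .
\]
The last expression exceeds $1.76$ at $\tau=2$ and $2.56$ at $\tau=3$.
\end{enumerate}
These cases cover all $k\ge2$ and all $0\le\tau\le3(k-1)/(k+1)$. \qed

\end{document}
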